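\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Fisher Metric and Ricci Pinching in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hamilton's pinching problem asks whether a complete manifold with $\Ric\ge\eps Rg\ge0$ must be compact or Ricci-flat. This is known in dimension three. We answer the question in higher dimensions, in both the K\"ahler and the Riemannian categories. For K\"ahler manifolds of complex dimension $m\ge2$ the answer is yes, with no hypothesis on sectional curvature or volume growth. In fact $\int_{B(x,r)}R^m\le C(r/\diam M)^\alpha$. The proof uses the Fisher metric of the heat kernel to control $R$ on most of each ball, and a comparison of Monge--Amp\`ere masses to control it on the remainder.

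For Riemannian manifolds the answer is no in every dimension $n\ge4$. We construct complete noncompact manifolds with positive, uniformly pinched Ricci curvature by gluing periodic Schwarzschild metrics into a flat torus bundle over a planar domain.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a complete connected Riemannian manifold with scalar curvature $R$. We call $g$ \emph{Ricci-pinched} if, for some $\eps>0$,
\begin{equation}\label{eq:pinch}
\Ric\ge\eps R\,g\ge0 .
\end{equation}
This condition is scale invariant and allows $R$ to decay at infinity, so Myers' theorem does not apply. Hamilton's pinching problem asks whether, for $n\ge3$, it nevertheless forces $M$ to be compact or Ricci-flat. The question is the intrinsic counterpart of his theorem on pinched convex hypersurfaces \cite{Ham}; see \cite[Conjecture 3.39]{CLN} and \cite{Ni05}.

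In dimension three the answer is yes, by work of Chen and Zhu \cite{CZ00}, Lott \cite{Lott}, Deruelle, Schulze and Simon \cite{DSS1}, and Lee and Topping \cite{LT1}. Huisken and Koerber \cite{HK} gave a second proof. The higher-dimensional results of Ni and Wu \cite{NW}, Lee and Topping \cite{LT2}, and Deruelle, Schulze and Simon \cite{DSS2} pinch curvature quantities stronger than $\Ric$. For K\"ahler manifolds, the pinching and gap theorems of Chen and Zhu \cite{CZ03} and Ni \cite{Ni05,Ni12} assume nonnegative bisectional curvature. The closest work under $\Ric\ge0$ alone is that of Liu \cite{Liu}, which treats Euclidean volume growth.

In this paper we prove that a Ricci-pinched K\"ahler manifold of complex dimension $m\ge2$ satisfies
\begin{equation}\label{eq:intro-main}
\int_{B(x,r)}R^m\,dg\le C\Big(\frac r{\diam M}\Big)^{\alpha},
\end{equation}
where $C$ and $\alpha>0$ depend only on $m$ and $\eps$ (Theorem \ref{thm:main}). Thus $M$ is compact or Ricci-flat. We also prove that the K\"ahler hypothesis cannot be removed in any dimension $n\ge4$ (Theorem \ref{thm:example}). To our knowledge both results are new.

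Our starting point is the \emph{Fisher metric} of the heat kernel $K_\tau(x,y)$,
\[
g^F_\tau=2\tau\int_M d_x\log K_\tau\otimes d_x\log K_\tau\;K_\tau\,dg(y).
\]
Chow and Koirala \cite{CK} studied this tensor along Ricci flow. They showed that the defect $g-g^F_\tau$ is nonnegative, that the heat operator applied to $\tau(g-g^F_\tau)$ is a square, and that large eigenvalues of $g^F_\tau$ detect splitting directions without any noncollapsing assumption. For a fixed metric a Ricci term appears. On a closed manifold the traced identity reads
\begin{equation}\label{eq:intro-square}
(\partial_\tau-\Delta)\Big(\frac\tau2\tr(g-g^F_\tau)\Big)
=2\tau^2\int_M\Big|\nabla_x^2\log K_\tau+\frac g{2\tau}\Big|^2K_\tau\,dg(y)
+\tau\langle\Ric,g^F_\tau\rangle .
\end{equation}
Ge \cite{Ge} and Koirala \cite{Koi} used this static form to study Gromov's volume growth conjecture. Under \eqref{eq:pinch} the last term is at least $\eps\tau R\tr g^F_\tau$. A single large Fisher eigenvalue therefore controls the whole Ricci tensor, and we show that such an eigenvalue is present on most of every ball.

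This leaves a small set on which the Fisher metric may degenerate and curvature may concentrate. The tip of the cigar soliton shows that this does happen when $n=2$. In complex dimension $m\ge2$ we exclude it by using that the Ricci form is closed and semipositive. An envelope argument, in the spirit of the holomorphic Morse inequalities \cite{Dem,Ber}, bounds its Monge--Amp\`ere mass in terms of solutions of a linear equation. Pinching turns this bound into a reverse H\"older inequality for $R$. The same argument gives results without pinching. For example, a noncompact complete K\"ahler manifold with $m\ge2$, positive Ricci curvature and quadratic scalar curvature decay has Euclidean volume growth.

The Fisher estimate holds on every Ricci-pinched manifold, but in the Riemannian category it cannot be upgraded to \eqref{eq:intro-main}. The end $dr^2+r^{2/n}g_{T^{n-1}}$ has positive pinched Ricci curvature, so it suffices to fill in a flat torus as a strictly convex boundary with $\Ric>0$. We do this with the periodic Schwarzschild metrics of Myers \cite{Myers} and Korotkin and Nicolai \cite{KN}. Each such metric expands one circle at a rate $a$ and contracts another at the slightly smaller rate $a-a^2$. Placing $n-2$ of them in cyclic order cancels the first-order terms and leaves every circle expanding. These examples are collapsed at infinity and have a small pinching constant. We do not address the Riemannian problem under Euclidean volume growth, or for $\eps$ close to $1/n$.

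Section \ref{sec:fisher} contains the Fisher estimates, and Section \ref{sec:mass} the comparison of Monge--Amp\`ere masses. Section \ref{sec:kahler} states the K\"ahler theorems. Section \ref{sec:example} describes the counterexamples and is independent of the preceding sections. The longer proofs are collected in Section \ref{sec:proofs}.

\section{The Fisher metric under nonnegative Ricci curvature}\label{sec:fisher}

\subsection{Conventions}
In Sections \ref{sec:fisher}--\ref{sec:kahler}, $(M^n,g)$ is complete and connected with $\Ric\ge0$. We write $|B|$ for volume, $(h)_B$ for the average of $h$ over $B$, and $P_\tau$ for the heat semigroup. The diameter may be infinite. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$.

Besides Bishop--Gromov and Laplacian comparison, we use four standard facts. The Li--Yau estimates \cite{LY} give
\begin{equation}\label{eq:gauss}
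K_\tau(x,y)+\sqrt\tau\,|\nabla_xK_\tau(x,y)|\le\frac{C}{|B(x,\sqrt\tau)|}\,e^{-d(x,y)^2/(C\tau)} .
\end{equation}
For bounded Lipschitz $\varphi$, the local Poincar\'e inequality and its reverse \cite[\S4.7]{BGL} are
\begin{equation}\label{eq:BL}
2\tau|\nabla P_\tau\varphi|^2\le P_\tau(\varphi^2)-(P_\tau\varphi)^2\le2\tau P_\tau|\nabla\varphi|^2 .
\end{equation}
For $s<t$ there is a smooth \emph{good cutoff} $0\le\eta\le1$, equal to $1$ on $B(x,s)$ and compactly supported in $B(x,t)$, with $t|\nabla\eta|+t^2|\Delta\eta|\le C(n,t/(t-s))$ \cite{CC}. Finally,
\begin{equation}\label{eq:reverse}
|B(x,s)|\le C(s/r)^c\,|B(x,r)|\qquad\text{for }s\le r\le\tfrac12\diam M .
\end{equation}
Indeed, $B(x,r)\setminus B(x,r/4)$ contains a ball of radius $r/4$, which carries a definite fraction of $|B(x,r)|$. Iterating this gives \eqref{eq:reverse}.

\subsection{The Fisher metric and its matrix bounds}

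\begin{definition}
The \emph{Fisher metric} at scale $\tau>0$ is
\[
g^F_\tau(V,V)=2\tau\int_M\frac{(\nabla^x_VK_\tau(x,y))^2}{K_\tau(x,y)}\,dg(y),\qquad V\in T_xM .
\]
We denote its largest eigenvalue with respect to $g$ by $\lambda_1(x;\tau)$.
\end{definition}

The following are the static forms of the matrix gradient estimate and the Cram\'er--Rao inequality in \cite{CK}.

\begin{lemma}\label{lem:matrix}
For every bounded $1$-Lipschitz function $f$,
\[
dP_\tau f\otimes dP_\tau f\le g^F_\tau\le g .
\]
\end{lemma}

\begin{proof}
Put $d\nu=K_\tau(x,\cdot)\,dg$. By \eqref{eq:gauss} we may differentiate under the integral, so
\[
\nabla_VP_\tau\varphi=\int_M\big(\varphi-P_\tau\varphi(x)\big)\nabla_V^x\log K_\tau\,d\nu=\int_M\varphi\,\nabla_V^x\log K_\tau\,d\nu .
\]
The first inequality in \eqref{eq:BL} and duality in $L^2(\nu)$ give $g^F_\tau\le g$. Cauchy--Schwarz and the second inequality in \eqref{eq:BL}, with $\varphi=f$, give the lower bound.
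\end{proof}

\subsection{The Ricci term}
We need only the following integrated consequence of \eqref{eq:intro-square}. It requires no curvature bound at infinity.

\begin{proposition}\label{prop:ricci}
Let $B=B(x,r)$ and $0<\tau_0\le r^2$. There is $\tau\in[\tau_0,2\tau_0]$ such that
\[
\big(\langle\Ric,g^F_\tau\rangle\big)_B\le C\tau_0^{-1}.
\]
\end{proposition}

\begin{proof}
See \S\ref{pf:ricci}.
\end{proof}

\subsection{One large Fisher eigenvalue}

\begin{proposition}\label{prop:eigen}
Let $B=B(x,r)$ with $8r\le\diam M$. For every $\tau>0$,
\[
\big|B\cap\{\lambda_1(\cdot\,;\tau)<1/4\}\big|\le C\,\frac{\sqrt\tau}r\,|B| .
\]
\end{proposition}

\begin{proof}
See \S\ref{pf:eigen}.
\end{proof}

\begin{corollary}\label{cor:fisher}
Let $B=B(x,r)$ with $8r\le\diam M$, and suppose that \eqref{eq:pinch} holds on $B$. For $p>1$ and $\delta\in(0,1)$,
\begin{equation}\label{eq:fisher}
(R)_B\le\frac{C}{\eps\delta^2r^2}+\delta^{1-1/p}\,(R^p)_B^{1/p}.
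\end{equation}
\end{corollary}

\begin{proof}
Take $\tau$ from Proposition \ref{prop:ricci} with $\tau_0=c\delta^2r^2$, and let $E=B\cap\{\lambda_1(\cdot\,;\tau)\ge1/4\}$. For small $c$, Proposition \ref{prop:eigen} gives $|B\setminus E|\le\delta|B|$. On $E$ we have $\eps R\le4\langle\Ric,g^F_\tau\rangle$. On $B\setminus E$ we use H\"older's inequality.
\end{proof}

\section{The Monge--Amp\`ere mass of a semipositive form}\label{sec:mass}

Now let $(M,g,\omega)$ be K\"ahler, with $n=2m$. For a real $(1,1)$-form $\theta$, let $\tr\theta$ and $\det\theta$ be the sum and the product of its $m$ eigenvalues with respect to $\omega$. We set $dd^c=2\sqrt{-1}\,\partial\bar\partial$, so that $\tr dd^c\psi=\Delta\psi$. The Ricci form $\rho$ is closed and semipositive, and $\tr\rho=R/2$.

\subsection{Comparison with a nonnegative potential}
In the next lemma, $\theta+dd^c\psi$ need not be semipositive and $\Omega$ need not be pseudoconvex.

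\begin{lemma}\label{lem:envelope}
Let $\theta\ge0$ be a smooth closed $(1,1)$-form. Let $\psi\ge0$ be smooth, with compact support in a relatively compact open set $\Omega$. Then
\[
\int_\Omega\det\theta\,dg\le m^{-m}\int_\Omega(\tr\theta+\Delta\psi)_+^m\,dg .
\]
\end{lemma}

\begin{proof}
See \S\ref{pf:envelope}.
\end{proof}

\subsection{A hole-filling inequality}
We choose $\psi$ so that $\Delta\psi$ spreads out the trace of $\theta$ over a slightly larger ball.

\begin{proposition}\label{prop:hole}
For concentric balls $B_s\subset B_t$ with $0<s<t$,
\begin{equation}\label{eq:hole}
\int_{B_t}\det\rho\,dg\le\int_{B_t\setminus B_s}R^m\,dg+A\,|B_t|\,(R)_{B_t}^m ,
\end{equation}
where $A$ depends only on $m$ and an upper bound for $t/(t-s)$.
\end{proposition}

\begin{proof}
See \S\ref{pf:hole}.
\end{proof}

\section{Ricci-pinched K\"ahler manifolds}\label{sec:kahler}

Throughout this section $M$ is K\"ahler of complex dimension $m\ge2$.

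\subsection{The pinching theorem}
Under \eqref{eq:pinch} we have $\det\rho\ge\eps^mR^m$. Inequality \eqref{eq:hole} then allows us to absorb the last term of \eqref{eq:fisher}.

\begin{proposition}\label{prop:local}
Suppose that \eqref{eq:pinch} holds on $B(x_0,4r_0)$ and that $8r_0\le\diam M$. Then
\[
(R^m)_{B(x_0,r_0)}\le C(m,\eps)\,r_0^{-2m}.
\]
\end{proposition}

\begin{proof}
See \S\ref{pf:local}.
\end{proof}

\begin{theorem}[K\"ahler pinching]\label{thm:main}
For $m\ge2$ and $\eps>0$ there are $C<\infty$ and $\alpha>0$ such that every complete connected K\"ahler manifold of complex dimension $m$ with $\Ric\ge\eps Rg\ge0$ satisfies
\[
\int_{B(x,r)}R^m\,dg\le C\Big(\frac r{\diam M}\Big)^\alpha\qquad\text{for all }x\in M,\ r>0 .
\]
In particular, $M$ is compact or Ricci-flat.
\end{theorem}

\begin{proof}
See \S\ref{pf:main}.
\end{proof}

\begin{corollary}[Noncollapsing]
If a compact Ricci-pinched K\"ahler manifold is not Ricci-flat, then $|M|\ge c(m,\eps)(\diam M)^{2m}$.
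\end{corollary}

\begin{proof}
The number $(2\pi)^{-m}\int_M\rho^m=c_1(M)^m$ is a positive integer. Covering $M$ by $C(m)$ balls of radius $\frac18\diam M$ and applying Proposition \ref{prop:local} gives $\int_M\rho^m\le C(m,\eps)|M|(\diam M)^{-2m}$.
\end{proof}

\subsection{Consequences without global pinching}

\begin{theorem}\label{thm:gap}
Let $M$ be a complete noncompact K\"ahler manifold with $\Ric\ge0$ and $m\ge2$. Fix $x_0\in M$ and write $B_r=B(x_0,r)$. Then
\begin{equation}\label{eq:gap}
\int_M\det\rho\,dg\le C(m)\limsup_{r\to\infty}\int_{B_{2r}\setminus B_r}R^m\,dg .
\end{equation}
Consequently:
\begin{enumerate}
\item If $R\in L^m$, or if $R=o(d(x_0,\cdot)^{-2})$, then $\det\rho\equiv0$.
\item If $\Ric>0$ at one point and $R=O(d(x_0,\cdot)^{-2})$, then $M$ has Euclidean volume growth.
\item If \eqref{eq:pinch} holds outside a compact set, then $\Ric=0$ outside that set.
\end{enumerate}
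\end{theorem}

\begin{proof}
See \S\ref{pf:gap}.
\end{proof}

\begin{remark}
The cigar soliton is Ricci-pinched and has $R\in L^1$, so both theorems fail for $m=1$.
\end{remark}

\section{Riemannian counterexamples}\label{sec:example}

\subsection{Flat tori as convex boundaries}

\begin{proposition}\label{prop:filling}
For every $n\ge4$ there is a compact connected Riemannian $n$-manifold $W$ with $\Ric>0$ whose boundary is a strictly convex flat torus.
\end{proposition}

\begin{proof}
See \S\ref{pf:filling}.
\end{proof}

We use Perelman's gluing theorem \cite[\S4]{Per}; a detailed proof is in \cite{BWW}. Suppose that two manifolds with $\Ric>0$ have isometric compact boundary components, and that the sum of the second fundamental forms for the outward normals is positive definite. Then their union carries a smooth metric with $\Ric>0$ that agrees with the given metrics outside a small neighborhood of the interface.

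\begin{theorem}[Failure of Riemannian pinching]\label{thm:example}
For every $n\ge4$ there is a complete connected noncompact Riemannian $n$-manifold with bounded curvature such that $\Ric\ge\eps Rg>0$ for some $\eps>0$.
\end{theorem}

\begin{proof}
Let $(T,g_T)=\partial W$. On $[r_0,\infty)\times T$ consider the metric $dr^2+(r/r_0)^{2/n}g_T$. Its sectional curvatures are $O(r^{-2})$, and its Ricci eigenvalues are
\[
\frac{(n-1)^2}{n^2r^2}\quad\text{in the radial direction},\qquad\frac1{n^2r^2}\quad\text{along }T .
\]
The outward principal curvatures of its boundary are $-1/(nr_0)$. For large $r_0$ we may therefore glue it to $W$. The resulting complete metric has $\Ric>0$. It is pinched far out by the displayed formulas, and on the remaining part by compactness.
\end{proof}

\subsection{The periodic Schwarzschild metrics}
The Ricci-flat building blocks for $W$ are the Riemannian versions of the solutions in \cite{Myers,KN}. We need their asymptotics uniformly in a small parameter.

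\begin{lemma}\label{lem:MKN}
For each sufficiently small $a>0$ there is a connected Ricci-flat $4$-manifold $N_a$ with a proper function $\varrho\ge0$ such that, on $\{\varrho>0\}$, the metric is
\begin{equation}\label{eq:weyl}
e^{2U}d\xi^2+e^{2\gamma-2U}(d\varrho^2+dw^2)+\varrho^2e^{-2U}d\phi^2 ,
\qquad\xi\in\R/\beta\Z,\quad w\in\R/\Z,\quad\phi\in\R/2\pi\Z .
\end{equation}
Here $U$ and $\gamma$ depend only on $(\varrho,w)$, and $\beta=4\pi a(1+O(a))$. For $\varrho\ge1$,
\begin{equation}\label{eq:asym}
U=a\log\varrho+O(e^{-\varrho}),\qquad\gamma=a^2\log\varrho+\gamma_0+O(e^{-\varrho}),
\end{equation}
where $\gamma_0=O(a^2)$ is a constant. The error estimates hold for derivatives of each order, uniformly in $a$.
\end{lemma}

\begin{proof}
See \S\ref{pf:MKN}.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of the estimate for the Ricci term}\label{pf:ricci}

\begin{proof}[Proof of Proposition \ref{prop:ricci}]
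Fix $y$, and put $K=K_\tau(\cdot,y)$ and $q_\tau=|\nabla K|^2/K$. Bochner's formula gives
\[
(\partial_\tau-\Delta)q_\tau=-2K|\nabla^2\log K|^2-2\,\frac{\Ric(\nabla K,\nabla K)}K .
\]
Let $\eta$ be a good cutoff for $B\subset B(x,2r)$. Multiplying by $\eta$ and integrating, we obtain
\[
2\int_{\tau_0}^{2\tau_0}\!\!\int_M\eta\,\frac{\Ric(\nabla K,\nabla K)}K\,dg\,d\tau
\le\int_M\eta\,q_{\tau_0}\,dg+\int_{\tau_0}^{2\tau_0}\!\!\int_M|\Delta\eta|\,q_\tau\,dg\,d\tau .
\]
All integrands are nonnegative, so we may integrate in $y$ and exchange the order of integration. By Lemma \ref{lem:matrix}, $\int_Mq_\tau\,dg(y)=\tr g^F_\tau/(2\tau)\le n/(2\tau)$. Hence
\[
\int_{\tau_0}^{2\tau_0}\!\!\int_B\langle\Ric,g^F_\tau\rangle\,dg\,\frac{d\tau}\tau\le C\,|B(x,2r)|\,(\tau_0^{-1}+r^{-2}).
\]
Volume doubling and averaging in $\tau$ finish the proof.
\end{proof}

\subsection{Proof of the lower bound for the top Fisher eigenvalue}\label{pf:eigen}

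\begin{proof}[Proof of Proposition \ref{prop:eigen}]
Choose $z$ with $d(x,z)=4r$ and set $f=\min\{d(z,\cdot),8r\}$. On $B(x,2r)$ we have $|\nabla f|=1$ almost everywhere, and $\Delta f$ is a measure with $\Delta f\le C/r$. For a good cutoff $\eta$ as above,
\[
\int\eta\,|\Delta f|=2\int\eta\,(\Delta f)_++\int\langle\nabla\eta,\nabla f\rangle\le C|B|/r .
\]
Also $|f-P_\tau f|\le C\sqrt\tau$ by \eqref{eq:gauss}. Integration by parts gives
\[
\int\eta\,\big(1-\langle\nabla P_\tau f,\nabla f\rangle\big)
=-\int(f-P_\tau f)\big(\langle\nabla\eta,\nabla f\rangle+\eta\,\Delta f\big)\le C\,\frac{\sqrt\tau}r\,|B| .
\]
By Lemma \ref{lem:matrix}, $|\nabla P_\tau f|^2\le\lambda_1(\cdot\,;\tau)\le1$. The integrand on the left is therefore nonnegative, and it is at least $1/2$ on $B\cap\{\lambda_1<1/4\}$.
\end{proof}

\subsection{Proof of the mass comparison}\label{pf:envelope}

We use the Bedford--Taylor theory of bounded plurisubharmonic (psh) functions; see \cite{BT,GZ}. The use of the contact set follows Berman \cite{Ber}.

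\begin{proof}[Proof of Lemma \ref{lem:envelope}]
Write $\theta_v=\theta+dd^cv$, and let $u$ be the supremum of all $\theta$-psh functions $v\le\psi$ on $M$. Its upper semicontinuous regularization is again a competitor, so $u$ is $\theta$-psh. Since $0$ is a competitor, $0\le u\le\psi$. Thus $u$ is bounded and compactly supported in $\Omega$. The current
\[
\theta_u^m-\theta^m=dd^c\Big(u\sum_{j=0}^{m-1}\theta_u^j\wedge\theta^{m-1-j}\Big)
\]
has integral zero, and so
\begin{equation}\label{eq:stokes}
\int_\Omega\theta^m=\int_\Omega\theta_u^m .
\end{equation}

The measure $\theta_u^m$ vanishes on the open set $\{u<\psi\}$. To see this, write $\theta=dd^c\varphi$ near a point of that set, and choose a ball on which $\sup(u+\varphi)<\inf(\psi+\varphi)$. Replace $u+\varphi$ on a smaller ball by its maximal psh extension. This produces a competitor that is at least $u$, hence equal to $u$, and whose Monge--Amp\`ere measure vanishes on the smaller ball.

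Let $Z=\{u=\psi\}$. At each point of $Z$ the smooth function $\psi$ touches $u$ from above. The sub-mean value inequality on complex lines gives $\theta_\psi\ge0$ on $Z$. For $\kappa>0$, both $u$ and $\psi$ are $(\theta+\kappa\omega)$-psh on the open neighborhood $\{\theta_\psi+\kappa\omega>0\}$ of $Z$. For locally bounded psh functions, Demailly's inequality (see \cite[Chapter 3]{GZ}) states that
\[
(dd^c\max\{v_1,v_2\})^m\ge\mathbf 1_{\{v_1\ge v_2\}}(dd^cv_1)^m+\mathbf 1_{\{v_1<v_2\}}(dd^cv_2)^m .
\]
Applying it locally to $u\le\psi$ gives
\[
\mathbf 1_Z\,\theta_u^m\le\mathbf 1_Z\,(\theta_u+\kappa\omega)^m\le\mathbf 1_Z\,(\theta_\psi+\kappa\omega)^m .
\]
Let $\kappa\to0$ and use \eqref{eq:stokes}. We obtain $\int_\Omega\det\theta\le\int_{\Omega\cap Z}\det\theta_\psi$. Since $\theta_\psi\ge0$ on $Z$, the arithmetic--geometric mean inequality completes the proof.
\end{proof}

\subsection{Proof of the hole-filling inequality}\label{pf:hole}

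\begin{proof}[Proof of Proposition \ref{prop:hole}]
Put $h=R/2$ and $\ell=(t-s)/4$. Constants $A$ depend only on $m$ and an upper bound for $t/\ell$. Choose a smooth function $0\le\chi\le1$, equal to $1$ on $B_s$ and supported in $B_{s+\ell}$. Let $\eta$ be a good cutoff for $B_{s+2\ell}\subset B_{s+3\ell}$. Define
\[
v=\int_0^{\ell^2}P_\tau(\chi h)\,d\tau,\qquad\psi=\eta v .
\]
Then $\psi\ge0$ is smooth and compactly supported in $B_t$, and
\[
h+\Delta\psi=(1-\chi)h+\eta P_{\ell^2}(\chi h)+2\langle\nabla\eta,\nabla v\rangle+v\Delta\eta .
\]
For $x\in B_t$ we have $|B(x,\ell)|\ge(\ell/2t)^n|B_t|$. Hence $P_{\ell^2}(\chi h)\le A(h)_{B_t}$ on $B_t$, by \eqref{eq:gauss}. The derivatives of $\eta$ are supported at distance at least $\ell$ from the support of $\chi$. On that set, \eqref{eq:gauss} and Bishop--Gromov give
\[
v+\ell|\nabla v|\le\frac{C}{|B(x,\ell)|}\int_0^{\ell^2}\Big(\frac\ell{\sqrt\tau}\Big)^{n+1}e^{-\ell^2/(C\tau)}d\tau\int_{B_t}h\le A\ell^2(h)_{B_t}.
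\]
Therefore $h+\Delta\psi\le h\,\mathbf 1_{B_t\setminus B_s}+A(h)_{B_t}$ on $B_t$. Apply Lemma \ref{lem:envelope} with $\theta=\rho$ and $\Omega=B_t$, and note that $2^{m-1}m^{-m}\le1$.
\end{proof}

\subsection{Proof of the local curvature estimate}\label{pf:local}

The argument combines Widman's hole-filling device with a standard covering and absorption step.

\begin{proof}[Proof of Proposition \ref{prop:local}]
Consider concentric balls with $B_{2r}\subset B(x_0,4r_0)$ and $2r\le r_0$. Write $\Phi(s)=\int_{B_s}R^m$. For $r\le s<t\le2r$, inequality \eqref{eq:hole} and $\det\rho\ge\eps^mR^m$ give
\[
\Phi(s)\le(1-\eps^m)\Phi(t)+A|B_t|(R)_{B_t}^m .
\]
Divide $[r,2r]$ into $J$ equal intervals and iterate. By volume doubling,
\[
\Phi(r)\le(1-\eps^m)^J\Phi(2r)+C_J|B_{2r}|(R)_{B_{2r}}^m .
\]
Now apply Corollary \ref{cor:fisher} on $B_{2r}$ with $p=m$:
\[
\Phi(r)\le\big((1-\eps^m)^J+2^mC_J\delta^{m-1}\big)\Phi(2r)+C(m,\eps,J,\delta)|B_{2r}|r^{-2m}.
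\]
Since $m\ge2$, we may choose first $J$ and then $\delta$ to obtain, for any $\kappa>0$,
\begin{equation}\label{eq:absorb}
\Phi(r)\le\kappa\,\Phi(2r)+C(m,\eps,\kappa)|B_{2r}|r^{-2m}.
\end{equation}

Call $B(y,s)$ admissible if $d(x_0,y)+4s\le4r_0$. Let $S$ be the supremum of $s^{2m}(R^m)_{B(y,s)}$ over admissible balls. It is finite because $R$ is bounded on $B(x_0,4r_0)$. Cover an admissible ball $B(y,s)$ by at most $C(m)$ balls $B(y_i,s/8)$ centered in it. Each $B(y_i,s/4)$ is admissible and has volume at most $2^n|B(y,s)|$. Summing \eqref{eq:absorb} with $r=s/8$ over the cover gives
\[
S\le C(m)\kappa S+C(m,\eps,\kappa).
\]
Choose $\kappa$ with $C(m)\kappa\le1/2$. Since $B(x_0,r_0)$ is admissible, the proposition follows.
\end{proof}

\subsection{Proof of the K\"ahler pinching theorem}\label{pf:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $B_r=B(x,r)$ and $\Phi(r)=\int_{B_r}R^m$. Let $r_0<\infty$ satisfy $8r_0\le\diam M$. Proposition \ref{prop:local} and Bishop's inequality give
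\begin{equation}\label{eq:bounded}
\Phi(r_0)\le C(m,\eps)\,|B_{r_0}|\,r_0^{-2m}\le C(m,\eps).
\end{equation}
For $r\le r_0$ and $0<\mu\le1/2$, H\"older's inequality on $B_{\mu r}$ and on its complement in $B_r$ yields
\[
|B_r|(R)_{B_r}^m\le2^{m-1}\Big(\frac{|B_{\mu r}|}{|B_r|}\Big)^{m-1}\Phi(r)+2^{m-1}\big(\Phi(r)-\Phi(\mu r)\big).
\]
Insert this into \eqref{eq:hole} with $s=r/2$ and $t=r$. By \eqref{eq:reverse} and $m\ge2$, we may fix $\mu=\mu(m,\eps)$ so that the first term contributes at most $\frac12\eps^m\Phi(r)$. Then
\[
\tfrac12\eps^m\Phi(r)\le C(m)\big(\Phi(r)-\Phi(\mu r)\big).
\]
Thus $\Phi(\mu r)\le\vartheta\Phi(r)$ with $\vartheta=\vartheta(m,\eps)<1$. Iteration and \eqref{eq:bounded} give
\[
\Phi(r)\le C(m,\eps)(r/r_0)^\alpha\qquad\text{for }r\le r_0 .
\]
If $M$ is noncompact, let $r_0\to\infty$. Then $R\equiv0$, and hence $\Ric\equiv0$. If $M$ is compact, take $r_0=\frac18\diam M$. The range $r>r_0$ follows from \eqref{eq:bounded} by covering $M$ with $C(m)$ balls of radius $r_0$.
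\end{proof}

\subsection{Proof of the estimate without global pinching}\label{pf:gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Put $V_j=|B_{2^j}|$ and $I_j=\int_{B_{2^j}\setminus B_{2^{j-1}}}R^m$. By \eqref{eq:hole} and H\"older's inequality on each annulus,
\[
\int_{B_{2^j}}\det\rho\le I_j+A\Big(V_j^{\frac1m-1}\int_{B_1}R+\sum_{i=1}^j\Big(\frac{V_i}{V_j}\Big)^{1-\frac1m}I_i^{1/m}\Big)^m .
\]
By \eqref{eq:reverse}, $V_i/V_j\le C2^{-c(j-i)}$, and in particular $V_j\to\infty$. Letting $j\to\infty$ proves \eqref{eq:gap}. Assertions (1) and (2) follow from \eqref{eq:gap} and Bishop--Gromov.

For (3), cover $B_{2r}\setminus B_r$ by $C(m)$ balls of radius $r/8$ centered in it. For large $r$, Proposition \ref{prop:local} applies to each of them, so the right side of \eqref{eq:gap} is finite. Hence $\det\rho\in L^1$, and pinching outside the compact set gives $R\in L^m$. By (1), $\det\rho\equiv0$. Thus $R=0$ wherever \eqref{eq:pinch} holds.
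\end{proof}

\subsection{Proof of the periodic Schwarzschild asymptotics}\label{pf:MKN}

\begin{proof}[Proof of Lemma \ref{lem:MKN}]
We recall the construction of \cite{Myers,KN} and track its dependence on $a$. The Weyl metric \eqref{eq:weyl} is Ricci-flat if $U$ is an axisymmetric harmonic function on $\R^3$, in cylindrical coordinates $(\varrho,w)$, and
\begin{equation}\label{eq:gamma}
\gamma_\varrho=\varrho(U_\varrho^2-U_w^2),\qquad\gamma_w=2\varrho U_\varrho U_w .
\end{equation}
With $K_0$ the modified Bessel function, let
\[
\Gamma(\varrho,w)=-2\log\varrho+4\sum_{j\ge1}K_0(2\pi j\varrho)\cos(2\pi jw).
\]
This is the periodic Green function of $\R^2\times\R/\Z$. It differs from $(\varrho^2+w^2)^{-1/2}$ by a smooth harmonic function near the origin. Set
\[
U(\varrho,w)=-\frac12\int_{-a/2}^{a/2}\Gamma(\varrho,w-\zeta)\,d\zeta .
\]
The expansion of $U$ in \eqref{eq:asym} follows from the decay of $K_0$; its error is in fact $O(ae^{-2\pi\varrho})$.

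Since $U$ is even and periodic in $w$, so is any solution $\gamma$ of \eqref{eq:gamma}. It is constant along the part of the axis outside the segment $|w|\le a/2$, and we normalize it to vanish there. On the line $w=1/2$ we have $\gamma_\varrho=\varrho U_\varrho^2$, with $U_\varrho=O(a)$ for $\varrho\le1$. Integrating along this line, and then in $w$, gives the expansion of $\gamma$ with $\gamma_0=O(a^2)$.

It remains to close up the metric at $\varrho=0$. Off the segment it closes smoothly because $\gamma=0$ on the axis. Near the segment, write $U$ and $\gamma$ as their Schwarzschild values for mass $a/2$ plus $\tilde U$ and $\tilde\gamma$. Then $\tilde U=O(a)$ is smooth, harmonic and even in $w$. In the coordinates $\varrho=\sqrt{r(r-a)}\sin\vartheta$ and $w=(r-a/2)\cos\vartheta$, the metric is
\[
e^{2\tilde U}\Big(1-\frac ar\Big)d\xi^2+e^{2\tilde\gamma-2\tilde U}\Big(\frac{dr^2}{1-a/r}+r^2d\vartheta^2\Big)+e^{-2\tilde U}r^2\sin^2\vartheta\,d\phi^2 .
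\]
As shown by Geroch and Hartle \cite{GH}, $\tilde U$ and $\tilde\gamma$ are smooth functions of $(r,\cos\vartheta)$, with $\tilde\gamma=0$ where $\sin\vartheta=0$ and $\tilde\gamma=2\tilde U-2\tilde U(0,a/2)$ where $r=a$. The metric therefore closes smoothly at $r=a$ when $\beta=4\pi a\,e^{-2\tilde U(0,a/2)}$.
\end{proof}

\subsection{Construction of the filling}\label{pf:filling}

\begin{proof}[Proof of Proposition \ref{prop:filling}]
Put $k=n-2\ge2$ and $\Lambda=\log(1/a)$. All asymptotic statements refer to $a\to0$ with $n$ fixed.

\smallskip\noindent\emph{Step 1: The model boundary of $N_a$.}
Discard the exponentially small errors in \eqref{eq:asym}. The level sets of $\varrho$ are then flat rectangular tori, whose $\phi$-, $\xi$- and $w$-circles have lengths
\[
2\pi\varrho^{1-a},\qquad\beta\varrho^a,\qquad e^{\gamma_0}\varrho^{a^2-a}.
\]
Define $t$ by $dt=\lambda\,d\log\varrho$, where $\lambda(\varrho)=e^{\gamma_0}\varrho^{a^2}$. The $(\varrho,\phi)$-part of the metric is conformal to $dt^2+d\phi^2$. The logarithmic $t$-derivatives of the three lengths are
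\begin{equation}\label{eq:rates}
\frac{1-a}\lambda,\qquad\frac a\lambda,\qquad\frac{a^2-a}\lambda .
\end{equation}
These numbers are unchanged by rescaling the metric. Dividing them by the radius of the $\phi$-circle gives the principal curvatures.

The ratio of the $\xi$-length to the $w$-length is $q(\varrho)=\beta e^{-\gamma_0}\varrho^{2a-a^2}$. Define $\varrho_0$ by $q(\varrho_0)=1$. Then $\log\varrho_0=(1+o(1))\Lambda/(2a)$, so $\lambda(\varrho_0)=1+o(1)$. Set
\[
b=a/\lambda(\varrho_0)=a(1+o(1)).
\]

\smallskip\noindent\emph{Step 2: A metric over a planar domain.}
Let $z_j$, $j\in\Z/k\Z$, be the $k$-th roots of unity in cyclic order. Put
\[
\sigma(z)=\min_j|z-z_j|,\qquad D=\{z\in\C:\ \sigma\ge a^2,\ |z|\le a^{-2}\}.
\]
Define $\ell_j$ on $D$ by modifying $\log|z-z_j|$ near the boundary, using fixed radial cutoff profiles. For $i\ne j$, interpolate on $2a^2\le|z-z_i|\le3a^2$ so that $\ell_j=\log|z_i-z_j|$ on $|z-z_i|\le2a^2$. Interpolate on $\frac13a^{-2}\le|z|\le\frac12a^{-2}$ so that $\ell_j=\log|z|$ on $|z|\ge\frac12a^{-2}$.

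In this step derivatives are Euclidean. The modification $e_j=\ell_j-\log|z-z_j|$ satisfies $|e_j|+\sigma|\nabla e_j|+\sigma^2|\nabla^2e_j|\le Ca^2$. Consequently
\[
|\ell_j|\le C\Lambda,\qquad\sigma|\nabla\ell_j|+\sigma^2|\nabla^2\ell_j|\le C,\qquad\sigma^2|\Delta\ell_j|\le Ca^2,\qquad\max_j\sigma|\nabla\ell_j|\ge1-Ca^2 .
\]
Let $L=\sum_j\ell_j$ and $Q=\sum_j\ell_j^2$. For small $a$,
\begin{equation}\label{eq:Q}
\sigma^2\Delta Q\ge1,\qquad\sigma|\nabla Q|+\sigma^2|\nabla^2Q|\le C\Lambda .
\end{equation}
On $D\times(\R/p\Z)^k$, with the period $p$ to be chosen, define
\[
g_D=e^{2f}|dz|^2+\sum_je^{2u_j}dx_j^2 ,
\]
where
\[
f=-\frac L{2k}-aQ,\qquad
u_j=b(\ell_j-\ell_{j-1})+\frac{a^2}2\ell_{j-1}-\frac{a^2}{4k}L-a^{5/2}Q .
\]
The terms of order $a$ cancel in the sum
\[
v:=\sum_ju_j=\frac{a^2}4L-ka^{5/2}Q .
\]
Hence
\[
\sigma|\nabla v|+\sigma^2|\nabla^2v|\le Ca^2,\qquad\sigma|\nabla u_j|\le Ca,\qquad\sigma|\nabla f|\le C .
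\]

The Ricci tensor of $g_D$ is block diagonal. Its eigenvalue in the $x_j$-direction is
\[
-e^{-2f}\big(\Delta u_j+\nabla v\cdot\nabla u_j\big)\ge e^{-2f}\sigma^{-2}\big(a^{5/2}-Ca^3\big),
\]
by \eqref{eq:Q}. If $\operatorname{Hess}_f$ denotes the Hessian of $e^{2f}|dz|^2$, its block over $D$ is
\[
-(\Delta f)|dz|^2-\operatorname{Hess}_fv-\sum_jdu_j\otimes du_j\ge\sigma^{-2}(a-Ca^2)|dz|^2 .
\]
Thus $\Ric_{g_D}>0$ for small $a$, whatever the value of $p$.

\smallskip\noindent\emph{Step 3: The boundary of $g_D$.}
Near each boundary circle of $D$, all the functions $\ell_j$ are radial. Every boundary component of $D\times(\R/p\Z)^k$ is therefore a flat rectangular torus. As in Step 1, its principal curvatures are the logarithmic $t$-derivatives of the circle lengths, divided by the radius of the circle in $D$.

Near the outer boundary take $t=\log|z|$, so that $\ell_j=t$ for all $j$. The derivatives are
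\[
\partial_t(t+f)=\tfrac12+o(1),\qquad\partial_tu_j=\tfrac14a^2+o(a^2).
\]
The outer boundary is thus strictly convex.

Near the $i$-th inner boundary take $t=\log|z-z_i|$. There $\ell_i=t$ and the other $\ell_j$ are constant, so
\begin{equation}\label{eq:inner}
\begin{aligned}
\partial_t(t+f)&=1-\frac1{2k}+o(1),&\qquad
\partial_tu_i&=b-\frac{a^2}{4k}+o(a^2),\\
\partial_tu_{i+1}&=-b+\frac{a^2}2-\frac{a^2}{4k}+o(a^2),&
\partial_tu_j&=-\frac{a^2}{4k}+o(a^2)\quad(j\ne i,i+1).
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 4: Matching the inner boundaries.}
On the $i$-th inner boundary, $u_i-u_{i+1}=O(a\Lambda)$. By the cyclic symmetry of the construction, this number does not depend on $i$. Define $\varrho_*$ by $q(\varrho_*)=e^{u_i-u_{i+1}}$. Then $\log(\varrho_*/\varrho_0)=O(\Lambda)$. It follows that $\varrho_*\ge e^{1/a}$ and
\begin{equation}\label{eq:lambda}
a/\lambda(\varrho_*)=b+O(a^3\Lambda).
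\end{equation}

Rescale $\{\varrho\le\varrho_*\}\subset N_a$ so that its model $\phi$-circle has the same length as the circle $|z-z_i|=a^2$ in $g_D$. Choose $p$ so that the $x_i$-circle has the length of the model $\xi$-circle. The same $p$ works for all $i$, by symmetry. By the choice of $\varrho_*$, the $x_{i+1}$-circle then has the length of the model $w$-circle. Finally, take the product of the rescaled region with $k-2$ circles having the lengths of the remaining $x_j$-circles.

Call the resulting compact Ricci-flat $n$-manifold $Y_i$. Its model boundary is isometric to the $i$-th inner boundary of $g_D$. By \eqref{eq:rates} and \eqref{eq:lambda}, its four rates, in the order of \eqref{eq:inner}, are
\[
1+o(1),\qquad b+o(a^2),\qquad-b+a^2+o(a^2),\qquad0 .
\]
Each exceeds the corresponding rate in \eqref{eq:inner} by at least $a^2/(5k)$. The outward normal of $Y_i$ points along $\partial_t$, and that of $D\times(\R/p\Z)^k$ along $-\partial_t$. Hence the sum of the two model second fundamental forms is positive definite.

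\smallskip\noindent\emph{Step 5: Gluing.}
We first make the Ricci curvature of $Y_i$ positive by an arbitrarily small conformal change, as in the deformations of Ehrlich \cite{Ehr}. Since $Y_i$ is connected and has nonempty boundary, it carries a smooth function $F$ without critical points. To obtain one, take a Morse function on the double and move its critical points into the other half. For $\Psi=e^{HF}$ with $H$ large, the tensor $(n-2)\nabla^2\Psi+(\Delta\Psi)g$ is positive definite. The metric $e^{-2s\Psi}g$ has Ricci tensor
\[
s\big((n-2)\nabla^2\Psi+(\Delta\Psi)g\big)+O(s^2),
\]
which is positive for all sufficiently small $s>0$.

By \eqref{eq:asym}, the true boundary metric and second fundamental form of $Y_i$ differ from the model ones by at most $Ca^{-C}\varrho_*^Ce^{-\varrho_*}$ in $C^2$. The powers account for the rescaling, and the norms are local, so they do not involve $p$. Since $\varrho_*\ge e^{1/a}$, this error is $O(a^N)$ for every $N$. Taking $s$ small enough preserves this bound.

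Extend the difference of the boundary metrics into the collar $a^2\le|z-z_i|\le2a^2$ with a cutoff, and add it to $g_D$. The two boundaries are now exactly isometric. On this collar $\sigma$ and $e^f$ lie between fixed powers of $a$, and the positivity margins in Steps 2 and 4 are bounded below by a fixed power of $a$. For small $a$, the modification therefore preserves both $\Ric>0$ and the strict inequality between the second fundamental forms.

Perelman's theorem now attaches $Y_1,\dots,Y_k$ to the inner boundary components. The result is a compact connected manifold $W$ with $\Ric>0$. Its boundary is the outer torus of Step 3, which is flat and strictly convex.
\end{proof}

\end{document}
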